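# Capping special cycles: Kudla's modularity conjecture on toroidal compactifications

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\overline X$ be a toroidal compactification of a Shimura variety of type $\mathrm O(n,2)$ or $\mathrm U(n,1)$. In every codimension, we prove that the closures of the special cycles can be corrected by a fixed finite collection of boundary cycles so that their generating series is a holomorphic modular form with values in the Chow group of $\overline X$. This proves a conjecture of Kudla, in the form stated by Greer and Tayou. In Chow groups it was known only for divisors and zero-cycles. We normalize the corrections by vanishing-period conditions, as Funke and Millson did for spectacle cycles. We also find an explicit modular completion of the uncorrected series in every codimension: on all of $\overline X$ in the unitary case, and away from the toric fibres in the orthogonal case.

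## 1. Introduction

### 1.1 Setting

Varieties are complex. Chow groups and cohomology have rational coefficients. We treat two cases together.

* **(O)** $k=\mathbb Q$, and $V$ is a quadratic space of signature $(n,2)$ with bilinear form $(\,,)$. Put $\langle x,y\rangle=\frac12(x,y)$ and $c=n-1$.
* **(U)** $k\subset\mathbb C$ is imaginary quadratic, and $(V,\langle\,,\rangle)$ is hermitian of signature $(n,1)$. Put $(x,y)=\operatorname{tr}_{k/\mathbb Q}\langle x,y\rangle$ and $c=n$.

For $x\in V^g$, let $Q(x)$ be its Gram matrix for $\langle\,,\rangle$, arranged so that $Q(xa)=a^*Q(x)a$. Let $L\subset V$ be an even $\mathcal O_k$-lattice, with dual $L^\vee$ for $(\,,)$. Let $\mathcal D$ be the symmetric domain, and let $\Gamma$ be a neat congruence group preserving $\mathcal D$ and $L$ and acting trivially on $L^\vee/L$. Put $X=\Gamma\backslash\mathcal D$. Let $\overline X$ be a smooth projective toroidal compactification, and let $\lambda$ be the first Chern class of the canonically extended tautological line bundle $\mathcal L$.

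Fix $1\le g\le n$. Suppose $x\in V^g$ spans a positive definite $k$-subspace $U$ of dimension $r$. The pointwise stabilizer $\Gamma_U$ of $U$ defines a Shimura variety $X_U$ for $U^\perp$, finite over $X$. Let $\overline Z(x)\in \mathrm{CH}^g(\overline X)$ be $(-\lambda)^{g-r}$ times the closure of the pushforward of $X_U$. If the span is not positive definite, put $\overline Z(x)=0$. For $\mu\in(L^\vee/L)^g$ set
$$
\overline Z(T,\mu)=\sum_{\substack{x\in\Gamma\backslash(\mu+L^g)\\ Q(x)=T}}\overline Z(x),
\qquad
\overline\Phi(\tau)=\sum_{T\ge0,\ \mu}\overline Z(T,\mu)\,q^T\mathfrak e_\mu ,
$$
where $q^T=e^{2\pi i\operatorname{tr}T\tau}$.

Let $M_g(L)$ be the finite-dimensional space of holomorphic Siegel or hermitian modular forms of genus $g$ and weight $\kappa=\frac12\dim_{\mathbb Q}V$ for the Weil representation $\rho_{L,g}$. A formal series with coefficients in a $\mathbb Q$-vector space $C$ is *modular* if every linear map $C\to\mathbb C$ sends it into $M_g(L)$. The dual of the span of its coefficients then embeds in $M_g(L)$, so this span is finite-dimensional.

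### 1.2 The problem and previous results

On the open variety $X$ the series is modular. This is due to Kudla–Millson [KM] in cohomology. In Chow groups it is due to Borcherds, Zhang and Bruinier–Raum [Bo, Zh, BR] in case (O), and to Liu and Raum [Li, Ra] in case (U).

On $\overline X$ modularity fails in general, and Kudla [Ku, Problem 3] asked for boundary corrections restoring it; see also [BRZ, Conjecture 1.1]. Greer and Tayou state the problem as follows [GT2, Conjecture 2.2, and §2.2 for the unitary version].

**Conjecture.** *For some smooth toroidal compactification there are finitely many boundary cycles $Y_i$ and rational numbers $a_i(T,\mu)$ such that the series with coefficients $\overline Z(T,\mu)+\sum_i a_i(T,\mu)Y_i$ is modular with values in $\mathrm{CH}^g(\overline X)$.*

The finiteness requirement is essential. If arbitrary boundary cycles were allowed, one could simply lift the modular series on $X$ linearly. But the boundary contains abelian varieties, whose Chow groups are in general infinite-dimensional, so modularity on $X$ does not control the closures.

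The best previous results are these.

* **Divisors.** The conjecture is due to Bruinier–Zemel [BZ] in case (O); see also [EGT, Ga]. It is due to Bruinier–Howard–Kudla–Rapoport–Yang [BHKRY] in case (U).
* **Zero-cycles.** It is due to Bruinier–Rosu–Zemel [BRZ]. In case (U) their result assumes convergence for general $k$.
* **Cohomology in case (U), for $2g\le n-1$.** Greer–Tayou [GT1] found explicit corrections and a non-holomorphic completion. They conjectured that both statements hold in Chow groups in every codimension [GT1, Conjecture 1.7].

Howard [Ho] announces a forthcoming paper extending Kudla–Millson theory to the unitary compactifications. It may overlap with our results in case (U).

### 1.3 Results

**Theorem A.** *In both cases, for every $\overline X$ and every $1\le g\le n$, the series $\overline\Phi$ is modular modulo the finite-dimensional space $R\subset\mathrm{CH}^g(\overline X)$ of boundary classes defined in §2.3. Consequently the classes $\overline Z(T,\mu)$ span a finite-dimensional space, and there are classes*
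$$\widetilde Z(T,\mu)\in\overline Z(T,\mu)+R$$
*whose generating series is modular. Thus the Conjecture holds.*

We call $\widetilde Z-\overline Z$ the *cap*. To describe the caps we need some notation.

A *boundary plane* is an isotropic $k$-subspace $J\subset V$ with $\dim_{\mathbb Q}J=2$. In case (O), let $F\subset\overline X$ be the union of the fibres over the zero-dimensional cusps of the Baily–Borel compactification $X^*$. In case (U), put $F=\emptyset$. The variety $X'=\overline X\smallsetminus F$ is independent of the cone decomposition. Its boundary is a disjoint union of smooth divisors $\iota_J:A_J\hookrightarrow X'$, indexed by the $\Gamma$-orbits of boundary planes.

In §2 we attach to $J$ a width $h_J$, a quadratic map $\theta:J^\perp/J\to \mathrm{CH}^1(A_J)$, and its trace $\eta$. Define the finite set
$$\Xi_J(T,\mu)=\{x\in(\mu+L^g)\cap (J^\perp)^g:\ Q(x)=T\}/(J\cap L)^g .$$
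For a positive definite matrix $v$, put $\sigma_v(x)=\sum_i\theta((xv^{1/2})_i)$. This expression is linear in $v$.

**Theorem B.** *Fix an ample class $H$ on $\overline X$. The classes $\widetilde Z(T,\mu)$ in Theorem A can be chosen to be normalized in the sense of §5.1. This determines them up to homologically trivial elements of $R$.*

*If $2g\le c$, it determines them uniquely in $\mathrm{CH}^g(\overline X)$, and the cap depends only on the cohomological restriction of $\overline Z(T,\mu)$ to the boundary. On $X'$ the cap is then independent of $H$. It is zero there for singular $T$, and for $T>0$ it equals*
$$
\sum_J h_J\,\iota_{J*}\sum_{x\in\Xi_J(T,\mu)}\det G\ \sum_{j=1}^g\frac{(c-2g)!}{(c-2g+j)!}\,(-\eta)^{j-1}\frac{\sigma_{G^{-1}}(x)^{g-j}}{(g-j)!},
\tag{1}
$$
*where $G=2T$ in case (O) and $G=T$ in case (U).*

**Theorem C.** *Let $v=\operatorname{Im}\tau$, and put*
$$
P_J(x,v)=\frac1{\det v}\sum_{j=1}^g\frac{(-\eta)^{j-1}}{(4\pi)^j}\,\frac{\sigma_v(x)^{g-j}}{(g-j)!}.
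$$
*For every $1\le g\le n$, the series*
$$
\widehat\Phi(\tau)=\overline\Phi(\tau)|_{X'}+\sum_Jh_J\sum_{T,\mu}\ \sum_{x\in\Xi_J(T,\mu)}\iota_{J*}P_J(x,v)\,q^T\mathfrak e_\mu
$$
*has coefficients in a finite-dimensional subspace of $\mathrm{CH}^g(X')_{\mathbb C}$, converges absolutely, and transforms with weight $\kappa$ and representation $\rho_{L,g}$.*

In case (U) we have $X'=\overline X$, so Theorem C proves the completion half of [GT1, Conjecture 1.7] in full. Theorem B gives explicit corrections in Chow groups for $2g\le n$. Proposition 6.2 shows that the correction half of that conjecture is false for $g=n$.

We do not give a closed formula for the part of the cap, or of the completion, supported on $F$. For $2g>c$ we do not prove that $R$ injects into cohomology.

### 1.4 Method

Our caps and their normalization are analogous to those of Funke and Millson [FM]. They close up a non-compact special cycle with a cap built from standard pieces of the boundary. They then remove the ambiguity in the cap by requiring a period to vanish. Here the standard pieces are toric strata and products of theta divisors. We show that this finite supply accounts for all the rational equivalences used in Zhang's inductive proof of modularity [Zh].

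The boundary calculation in §4 extends that of [GT1]. In §6 we use the embedding trick of Yuan–Zhang–Zhang [YZZ], in the manner of Howard–Madapusi [HM].

## 2. The boundary

### 2.1 Coordinates

We use the standard structure, algebraicity and functoriality of toroidal boundaries [AMRT, Pi].

Let $J$ be a boundary plane, and choose a Witt decomposition $V=J\oplus W\oplus J'$ over $k$. Then $W\cong J^\perp/J$ is positive definite of $k$-dimension $d=c-1$. Take a suitably oriented $\mathbb Z$-basis $e_1,e_2$ of $J\cap L$, and the dual basis $e_1',e_2'$ of $J'$. The points of $\mathcal D$ are the lines spanned by
$$
z=e_1'+te_2'+w-se_2+(ts-Q(w))e_1,\qquad
\operatorname{Im}t>0,\quad \operatorname{Im}s>\frac{Q(\operatorname{Im}w)}{\operatorname{Im}t}.
$$
Here $w\in W\otimes_{\mathbb Q}\mathbb C$, and $Q(w)=\frac12(w,w)$ is extended bilinearly. We have
$$(z,\bar z)=-4\big(\operatorname{Im}t\operatorname{Im}s-Q(\operatorname{Im}w)\big).$$
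In case (U) we also require $z$ to lie in the eigenspace on which $k$ acts through $k\subset\mathbb C$. Then $t\in k$ is constant, and $w$ ranges over the corresponding eigenspace $W^+$.

By neatness, the stabilizer $\Gamma_J$ acts trivially on $J^\perp/J$. Its subgroup acting trivially on $(t,w)$ consists of the translations $s\mapsto s+h_J\mathbb Z$, with $h_J>0$. These translations fix $J^\perp$ pointwise.

Put $u=e^{2\pi is/h_J}$. Then $(t,w,u)$ are local coordinates on $X'$, the divisor $A_J$ is $u=0$, and $z$ is a local frame of $\mathcal L$.

The coordinate $t$ defines a fibration $A_J\to Y_J$ whose fibres $A_{J,t}$ are abelian varieties of dimension $d$. The base $Y_J$ is an open congruence modular curve in case (O), and a point in case (U). The bundle $\mathcal L|_{A_J}$ is pulled back from the Hodge bundle of $Y_J$, whose twelfth power is trivial. Hence
$$\lambda|_{A_J}=0.\tag{2}$$

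**Lemma 2.1.** *Fix $T$ and a compact set of values of $(t,w)$. For $\operatorname{Im}s$ large, every $x\in(L^\vee)^g$ with $Q(x)=T$ and $(x,z)=0$ lies in $(J^\perp)^g$.*

*Proof.* Cauchy–Schwarz for the majorant at $z$ gives
$$(x_i,e_j)^2\le 2T_{ii}\cdot\frac{4|(e_j,z)|^2}{|(z,\bar z)|}.$$
The right side tends to zero, and $(x_i,e_j)$ is an integer. ∎

For $x=y+be_1+ae_2\in J^\perp$ with $y\in W$, we have
$$(x,z)=(y,w)+at+b.\tag{3}$$
Thus near $A_J$ the branches of a special cycle are cut out by affine equations that do not involve $u$. For positive definite $U$, the map $X_U\to X$ extends to a finite unramified map $\nu_U:X_U'\to X'$. The boundary divisors of $X'_U$ come from the boundary planes $J\subset U^\perp$.

### 2.2 Tautological classes

Let $E\to Y_J$ be the elliptic curve with fibres $\mathbb C/(\mathbb Z+\mathbb Zt)$. If $x\in L^\vee\cap J^\perp$ and $\gamma\in\Gamma_J$, then $\gamma x-x\in J\cap L$. So (3) defines a morphism $p_x:A_J\to E$ over $Y_J$, additive in $x$. Put
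$$\theta(x)=p_x^*[0]\in\mathrm{CH}^1(A_J).$$

The class $[0]$ is symmetric. Its restriction to the zero section vanishes, because the Hodge bundle is torsion. By the theorem of the cube, $\theta$ is therefore quadratic. Since $p_x=0$ for $x\in J\cap L$, it induces a quadratic map on $W$, satisfying
$$\theta(y)^2=0,\qquad \theta(\alpha y)=|\alpha|^2\theta(y)\quad(\alpha\in k).$$
On a fibre, $\theta(y)$ is represented by the form $\frac{i}{2\operatorname{Im}t}\,d(y,w)\wedge d\overline{(y,w)}$.

Extend $\theta$ to $W_{\mathbb R}$. Choose a basis $\varepsilon_1,\dots,\varepsilon_d$ of $W_{\mathbb R}$ over $k\otimes\mathbb R$ that is orthonormal for $(\,,)$ in case (O), and for $\langle\,,\rangle$ in case (U). The trace
$$\eta=\sum_a\theta(\varepsilon_a)$$
is a rational class, independent of the basis, and ample on the fibres.

Let $\mathcal T_J^r\subset\mathrm{CH}^r(A_J)$ be the span of the products of $r$ classes $\theta(y)$, $y\in W$. It is finite-dimensional, since $\theta$ is quadratic.

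**Lemma 2.2.** *Restriction $\mathcal T_J^r\to H^{2r}(A_{J,t})$ is injective. In case (O), its image is the space of monodromy invariants.*

*Proof.* In case (O), $\mathcal T_J^r$ is a quotient of $\operatorname{Sym}^r(\operatorname{Sym}^2W)$. As a $\mathrm{GL}(W)$-module, this symmetric power is the multiplicity-free sum of the irreducibles of highest weight $2\pi$, with $\pi$ a partition of $r$.

In a basis of $W$, polarizing $\theta(y)^2=0$ gives
$$\theta_{ab}\theta_{ef}+\theta_{ae}\theta_{bf}+\theta_{af}\theta_{be}=0.$$
In particular $\theta_{aa}\theta_{ab}=0$ and $2\theta_{ab}\theta_{ae}=-\theta_{aa}\theta_{be}$. So these relations kill every monomial in which one index occurs at least three times. The quotient by the relations is thus at most the irreducible of highest weight $(2^r)$, and is zero for $r>d$.

The map from this quotient to $H^{2r}(A_{J,t})=\bigwedge^{2r}(W\otimes\mathbb Q^2)$ is $\mathrm{GL}(W)$-equivariant. It is nonzero for $r\le d$, hence injective. The monodromy is Zariski dense in $\mathrm{SL}_2$, and the $\mathrm{SL}_2$-invariants are generated by the $\theta(y)$, by the first fundamental theorem of invariant theory.

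In case (U), $\theta$ is hermitian. Its components satisfy $\theta_{a\bar b}\theta_{e\bar f}=-\theta_{a\bar f}\theta_{e\bar b}$. Hence $\mathcal T_J^r\otimes\mathbb C$ is a quotient of $\bigwedge^rW^+\otimes\bigwedge^r\overline{W^+}$, which maps isomorphically onto $H^{r,r}(A_J)$. ∎

**Lemma 2.3.** *For $\beta\in\mathcal T_J^{g-1}$, the class $h_J\iota_{J*}\beta$ restricts to $-\eta\beta$ in $H^{2g}(A_{J,t})$. If $2g\le c$, this restriction vanishes only for $\beta=0$.*

*Proof.* The function $|u|\exp\big(2\pi Q(\operatorname{Im}w)/(h_J\operatorname{Im}t)\big)$ is $\Gamma_J$-invariant, so it defines a metric on the normal bundle of $A_J$. With $w_a=(\varepsilon_a,w)$, we have on a fibre
$$\partial\bar\partial\, Q(\operatorname{Im}w)=\tfrac14\sum_a dw_a\wedge d\bar w_a .$$
The normal bundle therefore has first Chern class $-\eta/h_J$ on the fibre. If $2g\le c$, then $2g-2<d$. Hard Lefschetz and Lemma 2.2 give the last assertion. ∎

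**Lemma 2.4.** *Let $U\subset J^\perp$ be positive definite of dimension $r$. The pushforward under $\nu_U$ of the boundary divisor of $X_U'$ attached to $J$ lies in $\iota_{J*}\mathcal T_J^r$.*

*Proof.* Choose the Witt decomposition so that $U\subset W$. Extend a basis $y_1,\dots,y_r$ of $U$ to a basis $y_1,\dots,y_d$ of $W$.

The group by which $\Gamma_J$ acts on $(t,w)$ contains, with finite index, a semidirect product of a translation lattice and an arithmetic subgroup of the Levi factor. After rescaling the $y_i$, the coordinates $(y_i,w)$ therefore give a finite étale cover
$$\pi:E_1^d\to A_J,\qquad \pi^*\theta(y_i)=\mathrm{pr}_i^*[0].$$
Here $E_1^d$ is the fibre power of the pullback of $E$ to a finite cover of $Y_J$.

The image of the boundary divisor is the image under $\pi$ of the subvariety $\{\mathrm{pr}_1=\dots=\mathrm{pr}_r=0\}$. This subvariety has class $\pi^*(\theta(y_1)\cdots\theta(y_r))$. Apply $\pi_*$. ∎

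### 2.3 The space of caps

Put
$$R'=\sum_J\iota_{J*}\mathcal T_J^{g-1}\subset\mathrm{CH}^g(X'),$$
and let $R$ be its inverse image in $\mathrm{CH}^g(\overline X)$. Every class in $R$ is supported on the boundary.

Since $\Gamma$ is neat, $F$ is a finite disjoint union of locally closed tori. Its Chow groups are therefore spanned by the closures of these strata. The localization sequence
$$\mathrm{CH}_{n-g}(F)\to\mathrm{CH}^g(\overline X)\to\mathrm{CH}^g(X')\to0$$
shows that $R$ is finite-dimensional, and that
$$\mathrm{CH}^g(\overline X)/R=\mathrm{CH}^g(X')/R'.$$

## 3. Proof of Theorem A

The modular group of genus $g$ is generated by its Siegel parabolic subgroup and the copy of $\mathrm{Mp}_2(\mathbb Z)$, or $\mathrm{SL}_2(\mathbb Z)$, attached to the first coordinate. This copy acts in $\rho_{L,g}$ as $\rho_{L,1}\otimes1$.

Every generating series in this paper is formally invariant under the Siegel parabolic. Indeed, $T$ is congruent to $Q(\mu)$ in each term, and we may substitute $x\mapsto xa$ for $a\in\mathrm{GL}_g(\mathcal O_k)$.

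We use two known theorems.

**Fact 1** ([Bo] in case (O), [Li] in case (U)). For $g=1$ and every $n\ge1$, the generating series is modular with values in $\mathrm{CH}^1(X)$.

**Fact 2** ([BR] in case (O), [Ra, Theorem B] in case (U)). Let $g\ge2$. Consider a formal series $\sum_{T\ge0,\mu}a(T,\mu)q^T\mathfrak e_\mu$ with complex coefficients, invariant under the Siegel parabolic in weight $\kappa$ and type $\rho_{L,g}$. Suppose that for every $T'$ of size $g-1$, the subseries in which $T$ has lower right block $T'$ converges and is invariant under the embedded $\mathrm{Mp}_2(\mathbb Z)$. Then the series belongs to $M_g(L)$.

Fact 2 is the modularity of symmetric formal Fourier–Jacobi series of cogenus $g-1$.

Fix $x'\in(L^\vee)^{g-1}$ spanning a positive definite space $U$ of dimension $r\le g-1<n$. Consider the map
$$\mathrm{CH}^1(X_U')\to\mathrm{CH}^g(X'),\qquad \beta\mapsto(-\lambda)^{g-1-r}\nu_{U*}\beta .$$
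It sends every boundary divisor into $R'$. If $r=g-1$, this is Lemma 2.4. If $r<g-1$, the image is zero by (2). By localization, the map descends to the open variety:
$$j_U:\mathrm{CH}^1(X_U)\longrightarrow\mathrm{CH}^g(X')/R'.$$

Write $y\in L^\vee$ as $y_1+y_2$, with $y_1\in U$ and $y_2\in U^\perp$. The tuple $(y,x')$ spans a positive definite space exactly when $y_2=0$ or $Q(y_2)>0$. In either case the definitions give
$$\overline Z(y,x')\equiv j_U\big(Z_U(y_2)\big)\pmod{R'}.$$
Here $Z_U(y_2)$ is the special divisor class on $X_U$, with $Z_U(0)=-\lambda$.

Put $L_1=L\cap U$ and $L_2=L\cap U^\perp$. The projection $L^\vee\to L_2^\vee$ is surjective, so $\Gamma_U$ acts trivially on $L_2^\vee/L_2$. Let $\Phi_U$ be the genus one series on $X_U$ for $L_2$.

The $\Gamma$-orbits of tuples whose last $g-1$ entries are equivalent to $x'$ are indexed by $y\in\Gamma_U\backslash L^\vee$. Modulo $R'$, their contribution to $\overline\Phi$ is
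$$
\operatorname{pr}\Bigg(\Big(\sum_{y_1\in L_1^\vee}q^{Q(y_1,x')}\mathfrak e_{y_1}\Big)\otimes j_U\Phi_U(\tau_{11})\Bigg)\otimes\mathfrak e_{x'} .
\tag{4}
$$
Here $\operatorname{pr}:\rho_{L_1,1}\otimes\rho_{L_2,1}\to\rho_{L,1}$ is the usual intertwiner. It sends $\mathfrak e_{y_1}\otimes\mathfrak e_{y_2}$ to $\mathfrak e_{y_1+y_2}$ if $y_1+y_2\in L^\vee$, and to $0$ otherwise.

The first factor in (4) is a Jacobi theta series of weight $\frac12\dim_{\mathbb Q}U$. By Fact 1, the second is modular of weight $\frac12\dim_{\mathbb Q}U^\perp$. So (4) converges and is invariant in weight $\kappa$ under the embedded $\mathrm{Mp}_2(\mathbb Z)$.

Only finitely many orbits of $x'$ contribute for a given $T'=Q(x')$. Applying Fact 2 after each linear functional shows that $\overline\Phi$ is modular modulo $R$. For $g=1$, (4) with $U=0$ already gives this.

Let $S$ be the span of $R$ and all the $\overline Z(T,\mu)$. Modularity makes $S/R$ finite-dimensional, so $S$ is finite-dimensional. For any linear section $\mathbf s:S/R\to S$, the classes
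$$\widetilde Z(T,\mu)=\mathbf s\big(\overline Z(T,\mu)\bmod R\big)\tag{5}$$
have a modular generating series, and differ from $\overline Z(T,\mu)$ by elements of $R$. For the $Y_i$ of the Conjecture, take boundary cycles representing a basis of $R$. ∎

**Remark.** This proof does not use that $\Gamma$ is congruence. Theorem A also extends to non-neat groups, with the usual orbifold multiplicities, and to arbitrary toroidal compactifications. To see this, dominate the given compactification by a smooth projective one at neat level, push forward, and divide by the degree.

## 4. Restriction to the boundary fibres

For $x\in(J^\perp)^g$ put $f(x)=\theta(x_1)\cdots\theta(x_g)$. Lemma 2.2 and the differential form representing $\theta$ give
$$f(xa)=|\det a|^2f(x)\qquad\big(a\in M_g(k\otimes\mathbb R)\big).\tag{6}$$

**Lemma 4.1.** *In $H^{2g}(A_{J,t})$ we have $\overline Z(T,\mu)|_{A_{J,t}}=\sum_{x\in\Xi_J(T,\mu)}f(x)$.*

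*Proof.* If $T$ is singular, the left side vanishes by (2) and the right side by (6).

Let $T>0$. By Lemma 2.1, the branches near the fibre are the loci $(x,z)=0$ with $x\in(\mu+L^g)\cap(J^\perp)^g$ and $Q(x)=T$. By (3) they are transverse to the fibre. The branches in one coset of $(J\cap L)^g$ together cut out the zero scheme of $(p_{x_1},\dots,p_{x_g})$, whose class is $f(x)$. ∎

**Lemma 4.2.** *The image of $\widehat\Phi$ in $H^{2g}(A_{J,t},\mathbb C)$ converges absolutely and transforms with weight $\kappa$ and representation $\rho_{L,g}$.*

*Proof.* Put $\theta_i=\theta((xv^{1/2})_i)$. Since $\theta_i^2=0$, the class $\sigma_v(x)^r/r!$ is the $r$-th elementary symmetric polynomial in the $\theta_i$. By (6),
$$
f(x)-\eta P_J(x,v)=\frac1{\det v}\prod_{i=1}^g\Big(\theta_i-\frac{\eta}{4\pi}\Big)
=\frac{(e^{-\Delta/8\pi}f)(xv^{1/2})}{\det v}.
\tag{7}
$$
Here $\Delta$ is the Laplacian of $W_{\mathbb R}^g$ for $(\,,)$, and we used $\Delta\theta=2\eta$. By Lemmas 2.3 and 4.1, the restricted series is the sum of (7), times $q^{Q(x)}\mathfrak e_x$, over $x\in(L^\vee\cap J^\perp)^g/(L\cap J)^g$.

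Let $M=(L\cap J^\perp)/(L\cap J)$, a positive definite even lattice. The standard intertwiner $\rho_{M,1}\to\rho_{L,1}$ sends $\mathfrak e_\nu$ to the sum of the $\mathfrak e_x$ over the lifts of $\nu$ to $(L^\vee\cap J^\perp)/(L\cap J^\perp)$. Our series is the image, under the $g$-th tensor power of this map, of the theta series of $M$ weighted by (7).

For a polynomial $f$ satisfying (6), this theta series transforms with weight $\frac12\dim_{\mathbb Q}W+2=\kappa$; see [Ro], and [GT1, Ho] for the hermitian case. Here one can also see it directly. The Schwartz function
$$\prod_i\big(\theta(y_i)-\eta/4\pi\big)e^{-2\pi Q(y_i)}$$
is a product of genus one functions of weight $\kappa$. It is invariant under $\mathrm O(g)$, respectively $\mathrm U(g)$. That group and the $g$ rotation groups generate the maximal compact subgroup, so the function has scalar weight $\kappa$.

The restricted series is thus invariant under the embedded $\mathrm{Mp}_2(\mathbb Z)$. It is also invariant under the Siegel parabolic. ∎

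## 5. Normalizing the caps

### 5.1 The period conditions

On a polarized smooth projective variety, the Hodge inner product $\int\alpha\wedge*\beta$ of harmonic representatives is positive definite. Weil's formula expresses $*$ on classes of type $(g,g)$ rationally in terms of the Lefschetz decomposition. So the inner product is rational on algebraic classes, and depends there only on the class of the polarization.

Let $D=\overline X\smallsetminus X$, and let $D_i$ be the normalizations of its components. Define three positive semidefinite rational forms on $\mathrm{CH}^g(\overline X)$:

* $b_1$ is the sum over $J$ of the inner products of the restrictions to $(A_{J,t},\eta)$;
* $b_2$ is the sum of the inner products of the restrictions to $(D_i,H)$;
* $b_3$ is the inner product on $(\overline X,H)$.

Put $R_0=R$ and $R_i=\{Y\in R_{i-1}:b_i(Y,Y)=0\}$. Then $R_3$ is the homologically trivial part of $R$.

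**Definition 5.1.** A class $Z$ is *normalized* if $b_i(Z,Y)=0$ for all $Y\in R_{i-1}$ and $i=1,2,3$.

These conditions are the analogue of the vanishing period that fixes the lenses of a spectacle cycle in [FM].

Any class can be normalized by adding successively elements of $R_0$, $R_1$ and $R_2$. Each step is possible because $b_i$ is definite on $R_{i-1}/R_i$. It preserves the earlier conditions because a null vector of a semidefinite form lies in its radical. The result is unique modulo $R_3$.

The normalized classes in $S$ therefore form a subspace that surjects onto $S/R$ with kernel $R_3$. Choosing the section in (5) with values in this subspace proves the first paragraph of Theorem B.

### 5.2 Uniqueness in the Chow group

**Proposition 5.2.** *If $2g\le c$, then $R_1=\ker(R\to R')$ and $R_2=0$.*

*Proof.* The divisors $A_J$ are disjoint, so the first assertion follows from Lemma 2.3. This finishes case (U), where $R=R'$.

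In case (O), let $\alpha\in R_2$ and put $m=n-g$. By the first assertion, $\alpha$ is the image of some $a\in\mathrm{CH}_m(F)$.

We use two standard properties of intersection cohomology [BBD].

* The boundary of $X^*$ has codimension at least $c$. So $IH^j(X^*)\to H^j(X)$ is bijective for $j<c$ and injective for $j=c$.
* By the decomposition theorem, $IH^j(X^*)$ is a summand of $H^j(\overline X)$, compatibly with the maps from $H^j_c(X)$ and to $H^j(X)$.

*Step 1: $\alpha$ is homologically trivial on $\overline X$.* Its class vanishes on every $D_i$, hence on $D$ by [De, Proposition 8.2.7]. So it comes from some $\beta\in H_c^{2g}(X)$. Since $\alpha$ is supported on $D$, the image of $\beta$ in $H^{2g}(X)$ is zero. As $2g\le c$, its image in $IH^{2g}(X^*)$ is zero, and hence so is its image in $H^{2g}(\overline X)$.

*Step 2: $a$ is homologically trivial on $D$.* Since $2g-1<c$, the map $H^{2g-1}(\overline X)\to H^{2g-1}(X)$ is surjective. By Poincaré duality and the Borel–Moore sequence, $H_{2m}(D)\to H_{2m}(\overline X)$ is injective.

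Put $A=\bigsqcup_J A_J=D\smallsetminus F$. It follows that $\operatorname{cl}(a)$ lies in the image of the boundary map
$$\partial:H^{2g-3}(A)(n-1)=H^{BM}_{2m+1}(A)\longrightarrow H_{2m}(F).$$
Write $\mathsf W$ for the weight filtration. The class $\operatorname{cl}(a)$ lies in $\mathsf W_{-2m}$, the lowest weight part of the target. By strictness, $\operatorname{cl}(a)=\partial\xi$ with $\xi\in \mathsf W_{2g-2}H^{2g-3}(A)$. Moreover, $\partial$ kills $\mathsf W_{2g-3}H^{2g-3}(A)$.

*Step 3: $\xi$ comes from modular units.* If $g=1$, then $\xi=0$. Let $g\ge2$, write $\pi:A_J\to Y_J$ for the projection, and let $\mathbb H$ be the first cohomology local system of $E/Y_J$.

The curve $Y_J$ is affine, and odd-degree cohomology of the fibre has no monodromy invariants. The Leray spectral sequence therefore gives
$$H^{2g-3}(A_J)=H^1(Y_J,R^{2g-4}\pi_*\mathbb Q).$$
The coefficient system is a sum of Tate twists of the $\operatorname{Sym}^j\mathbb H$. By the Hodge-theoretic Eichler–Shimura theorem [Zu], $H^1(Y_J,\operatorname{Sym}^j\mathbb H)$ has weights $j+1$ and $2j+2$. So a summand of type $j$ contributes only the weights $2g-3$ and $2g-2+j$.

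Thus only the constant summands contribute to weight $2g-2$. By Lemma 2.2, their contribution is $\operatorname{Gr}^{\mathsf W}_2H^1(Y_J)\otimes\mathcal T_J^{g-2}$. By the Manin–Drinfeld theorem, $\operatorname{Gr}_2^{\mathsf W}H^1(Y_J)$ is spanned by the classes $\frac1{2\pi i}\,d\log\phi$ with $\phi\in\mathcal O(Y_J)^\times$.

Hence, modulo $\mathsf W_{2g-3}$, the class $\xi$ is a rational combination of classes $\frac1{2\pi i}\,d\log\phi\cup[B]$, where $B\subset A_J$ is a subvariety of dimension $m+1$. Up to sign, $\partial$ sends such a class to the class of $\operatorname{div}(\phi|_{\overline B})$. This cycle is supported on $F$, and it is rationally trivial on $\overline X$.

*Step 4: conclusion.* We have found $a'\in\mathrm{CH}_m(F)$ that maps to zero in $\mathrm{CH}^g(\overline X)$ and satisfies $\operatorname{cl}(a')=\operatorname{cl}(a)$. For $g=1$, take $a'=0$.

Totaro [To, Theorem 3] proves that for a linear scheme, the cycle map $\mathrm{CH}_m\to \mathsf W_{-2m}H^{BM}_{2m}$ is an isomorphism with rational coefficients. Since $F$ is stratified by tori, it is a linear scheme. So $a=a'$ and $\alpha=0$. ∎

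For $2g\le c$, the cap is therefore unique. It is determined by $b_1$ and $b_2$, which involve only restrictions to the boundary.

### 5.3 The explicit formula

Assume $2g\le c$. By Proposition 5.2, the first period condition alone determines the cap on $X'$.

Let $\Lambda$ be the adjoint of multiplication by $\eta$ on $H^*(A_{J,t})$. By Lemma 2.3, the first condition holds whenever $\Lambda$ kills the restriction to each fibre. For singular $T$, the restriction of $\overline Z(T,\mu)$ is already zero. It remains to check (1) for $T>0$.

Let $x\in\Xi_J(T,\mu)$. The tuple $\varepsilon=xG^{-1/2}$ is orthonormal in $W_{\mathbb R}$. Let $s_r=\sigma_{G^{-1}}(x)^r/r!$, the $r$-th elementary symmetric polynomial in $\theta(\varepsilon_1),\dots,\theta(\varepsilon_g)$. Put $a_j=(c-2g)!/(c-2g+j)!$.

By Lemmas 2.3 and 4.1, the contribution of $x$ to the restriction of $\overline Z(T,\mu)$ plus (1) is $\det G$ times
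$$\omega=\sum_{j=0}^g(-1)^ja_j\,\eta^js_{g-j}.$$
We have $\Lambda s_r=(g-r+1)s_{r-1}$, with $s_{-1}=0$. The Lefschetz commutation relations then give
$$\Lambda(\eta^js_{g-j})=(j+1)\,\eta^js_{g-j-1}+j(c-2g+j)\,\eta^{j-1}s_{g-j}.$$
So the coefficient of $\eta^{j-1}s_{g-j}$ in $\Lambda\omega$ is
$$(-1)^jj\big((c-2g+j)a_j-a_{j-1}\big)=0.$$
This proves Theorem B. ∎

For $g=1$ in case (U), the weight attached to each $x$ in (1) is $T/(n-1)$. This is the factor found in [BHKRY].

## 6. The completion

### 6.1 Low codimension

Assume $2g\le c$. Let $S'$ be the image of $S$ in $\mathrm{CH}^g(X')$. By Lemma 2.3, the map
$$S'\longrightarrow S'/R'\ \oplus\ \bigoplus_JH^{2g}(A_{J,t})$$
is an injection of finite-dimensional spaces. The image of $\widehat\Phi$ in the first summand is modular by Theorem A. Its images in the other summands converge and transform correctly by Lemma 4.2. This proves Theorem C for $2g\le c$.

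The boundary sum in $\widehat\Phi$ always converges absolutely, since it is a positive definite theta series with polynomial weights. So $\overline\Phi|_{X'}$ also converges absolutely when $2g\le c$.

### 6.2 A pullback formula

Let $N$ be a positive definite even $\mathcal O_k$-lattice, possibly zero, and put $L^\sharp=L\oplus N$. Choose a group $\Gamma^\sharp$ for $L^\sharp$ as in §1.1, and a congruence subgroup $\Gamma_1\subset\Gamma\cap\Gamma^\sharp$. These give a morphism $i:X_1'\to X'^{\sharp}$. Put
$$\vartheta_N=\sum_{y\in(N^\vee)^g}q^{Q(y)}\mathfrak e_y .$$

**Lemma 6.1.** *As formal series on $X_1'$,*
$$i^*\overline\Phi^\sharp=\overline\Phi_1\otimes\vartheta_N,\qquad i^*\widehat\Phi^\sharp=\widehat\Phi_1\otimes\vartheta_N .$$

*Proof.* Let $x^\sharp=x+y$, with $x\in(L^\vee)^g$ and $y\in(N^\vee)^g$, span a positive definite space $U^\sharp$. Let $U$ be the span of $x$. The equations $(x^\sharp,z)=0$ pull back to $(x,z)=0$.

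In the interior these have no solution unless $U$ is positive definite. The same holds in a boundary chart. Indeed, by Lemma 2.1 we may assume $U\subset J^\perp$ there. If $U$ is not definite, it contains a nonzero $e\in J$, and $(e,z)\neq0$ by (3).

Conversely, if $U$ is positive definite then so is $U^\sharp$, for every $y$. In every chart the equations then cut out a smooth subscheme of codimension $\dim U$.

Hence the fibre product of $X'_1$ with the disjoint union of the varieties $X'^{\sharp}_{U^\sharp}$ is the disjoint union of the varieties $X'_{1,U}$, indexed by the $\Gamma_1$-orbits of such pairs $(x,y)$. The defining equations are sections of $\mathcal L^{-1}$, and the linear relations among them have constant coefficients. So the excess bundle is a sum of $\dim U^\sharp-\dim U$ copies of $\mathcal L^{-1}$.

By the excess intersection formula [Fu, §§6.3, 6.6], the pair $(x,y)$ contributes
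$$(-\lambda)^{g-\dim U^\sharp}(-\lambda)^{\dim U^\sharp-\dim U}\,\nu_{U*}[X'_{1,U}]=\overline Z(x).$$
Since $Q(x^\sharp)=Q(x)+Q(y)$, the first formula follows.

For a boundary plane $J\subset V$, the map $i$ is given in coordinates by $(t,w,u)\mapsto(t,w,u^{h_J/h_J^\sharp})$, where $h_J$ is now the width for $\Gamma_1$. Therefore
$$i^*\big(h^\sharp\iota^\sharp_*\beta\big)=\sum_J h_J\,\iota_{J*}(\beta|_{A_J}),$$
where the sum is over the divisors $A_J$ mapping to the given boundary divisor of $X'^\sharp$.

By definition, $\theta^\sharp(x+y)$ restricts to $\theta(x)$. Hence $\eta^\sharp$ restricts to $\eta$. The formula for $P_J$ does not involve $n$, so $P^\sharp_J(x+y,v)$ restricts to $P_J(x,v)$. Summing over $x$ and $y$ gives the second formula. ∎

### 6.3 Proof of Theorem C in general

Take $N$ of rank so large that $2g\le c^\sharp$. Let $p:X_1'\to X'$ be the finite covering. The map $p^*$ is injective on rational Chow groups. Lemma 6.1 with the zero lattice gives $p^*\overline\Phi=\overline\Phi_1$ and $p^*\widehat\Phi=\widehat\Phi_1$. Thus
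$$p^*\overline\Phi\otimes\vartheta_N=i^*\overline\Phi^\sharp,\qquad p^*\widehat\Phi\otimes\vartheta_N=i^*\widehat\Phi^\sharp.\tag{8}$$

To prove convergence, fix $v>0$. Rescale $N$ so that
$$\sum_{0\ne y\in N^g}e^{-2\pi\operatorname{tr}Q(y)v}<1 .$$
The $\mathfrak e_0$-component of $\vartheta_N$ then has a formal inverse, given by a geometric series, that converges absolutely at $\operatorname{Im}\tau=v$. By §6.1, $i^*\overline\Phi^\sharp$ also converges absolutely there. By (8), so does $\overline\Phi|_{X'}$. Since $v$ was arbitrary, $\overline\Phi|_{X'}$ and $\widehat\Phi$ converge absolutely and locally uniformly.

By §6.1, $i^*\widehat\Phi^\sharp$ transforms with weight $\kappa+\frac12\operatorname{rank}_{\mathbb Z}N$ and representation $\rho_{L,g}\otimes\rho_{N,g}$. The nonzero holomorphic form $\vartheta_N$ has weight $\frac12\operatorname{rank}_{\mathbb Z}N$ and representation $\rho_{N,g}$. Cancelling it in (8) gives the transformation law of $\widehat\Phi$ on a dense open set, and then everywhere by continuity. ∎

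**A check on the constants.** Ignoring torsion, take the even unimodular lattice of signature $(2,2)$, so that $X=Y(1)\times Y(1)$. There are two boundary divisors $A_1,A_2$, both of width one. The special divisors are twice the Hecke correspondences, and $\lambda=\frac1{12}(A_1+A_2)$. Hence $\overline\Phi=-\frac1{12}E_2\cdot(A_1+A_2)$. Theorem C adds $\frac1{4\pi v}(A_1+A_2)$, which replaces $E_2$ by its classical completion $E_2-\frac3{\pi v}$.

### 6.4 Top codimension

The corrections of [GT1, Theorem 1.4] vanish unless $T>0$, and are sums over tuples in $W^g$ with Gram matrix $T$. In case (U) we have $\dim W=n-1$, so they all vanish for $g=n$. The correction half of [GT1, Conjecture 1.7] would therefore make $\overline\Phi$ itself modular in that codimension.

**Proposition 6.2.** *In case (U), if $X$ is not compact and $g=n$, then $\deg\overline\Phi$ is not modular.*

*Proof.* Otherwise, by Theorem C, $\deg(\widehat\Phi-\overline\Phi)$ would transform like a modular form. Restrict its $\mathfrak e_0$-component to $\tau=\zeta\cdot1_n$. The result is an almost holomorphic modular form for a finite-index subgroup of $\mathrm{SL}_2(\mathbb Z)$. As a polynomial in $1/\operatorname{Im}\zeta$, it has no term of degree zero.

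An almost holomorphic modular form is determined by that term [KZ], so this form vanishes. But the coefficient of $(\operatorname{Im}\zeta)^{-n}$ has constant Fourier coefficient
$$\frac{(-1)^{n-1}}{(4\pi)^n}\sum_Jh_J\deg\big(\eta^{n-1}\big),$$
which is nonzero because $\eta$ is ample on each $A_J$. ∎
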